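\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Entropic Selection for Monge's Problem\\ with Rough and Overlapping Marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that entropic optimal transport plans for the Euclidean distance cost on $\R^d$, $d\ge2$, converge as the regularization vanishes whenever the marginals have finite entropy and finite first moments. The supports may overlap and be unbounded, and the densities need not be continuous. Earlier theorems required disjoint compact supports and regular densities. We identify the limit on the transport rays and show that the excess transport cost is $O(\eps)$. For absolutely continuous marginals of infinite entropy, convergence holds outside a set of parameters of logarithmic density zero. For singular marginals it can fail, even if the supports are disjoint and compact and the mass of a ball of radius $r$ exceeds $r^d$ only by an arbitrarily slowly diverging factor.
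\end{abstract}

\section{Introduction}

Monge's problem asks how to move one distribution of mass onto another with the least average displacement. Its solutions move mass along a family of segments, the transport rays, whose geometry underlies the existence theorems of Evans and Gangbo \cite{EG} and of Caffarelli, Feldman and McCann \cite{CFM}. Within a ray the cost prescribes only the direction of motion, so there are usually many optimal plans.

Adding a small multiple of the relative entropy makes the minimizer unique and easy to compute \cite{Cut}. The selection problem is to decide whether this minimizer converges when the penalty is removed, and to find the limit. In dimension $d\ge2$ the problem has been treated by Aryan and Ghosal \cite{AG} and by Nutz and Zhong \cite{NZ} for regular densities on disjoint compact sets. We solve it for marginals of finite entropy in arbitrary position, and we show that it has a negative answer for general measures.

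Let $\mu,\nu$ be probability measures on $\R^d$ with finite first moments, and let $\Gamma(\mu,\nu)$ be the set of their couplings. We write $\mathsf H$ for relative entropy and set
\begin{equation}\label{eq:eot}
v_\eps:=\min_{\pi\in\Gamma(\mu,\nu)}\Big\{\int\|x-y\|\dd\pi+\eps\,\mathsf H(\pi\mid\mu\otimes\nu)\Big\},\qquad
v_0:=\min_{\pi\in\Gamma(\mu,\nu)}\int\|x-y\|\dd\pi .
\end{equation}
The minimizer of the first problem is denoted by $\pi^\eps$. Minimizers of the second are called optimal plans.

To describe the limit, suppose that $\mu$ and $\nu$ are absolutely continuous, and parametrize each transport ray $\mathcal R$ by arc length in the direction of transport. The measures $\mu,\nu$ and every optimal plan $\pi$ disintegrate along the rays into $\mu_{\mathcal R},\nu_{\mathcal R}$ and $\pi_{\mathcal R}$ (see Section~\ref{sec:restriction}). An \emph{active interval} of $\mathcal R$ is a connected component of the open set
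\[
\{r:\ \mu_{\mathcal R}((-\infty,r))>\nu_{\mathcal R}((-\infty,r))\}.
\]
Every optimal plan moves the mass of each active interval forward within that interval and leaves all other mass in place.

\begin{theorem}\label{thm:main}
Let $d\ge2$, and let $\mu=p\dd x$ and $\nu=q\dd y$ be probability measures on $\R^d$ with finite first moments.
\begin{enumerate}
\item[(a)] There is exactly one optimal plan $\pi^*$ such that, for almost every ray $\mathcal R$ and every active interval $J$ of $\mathcal R$,
\begin{equation}\label{eq:form}
\pi^*_{\mathcal R}(\mathrm ds,\mathrm dt)=e^{\mathfrak f(s)+\mathfrak g(t)}\,(t-s)_+^{\frac{d-1}2}\,\mu_{\mathcal R}(\mathrm ds)\,\nu_{\mathcal R}(\mathrm dt)\quad\text{on }J\times J
\end{equation}
for some Borel functions $\mathfrak f,\mathfrak g:J\to\R$.
\item[(b)] If $\int p\log^+p<\infty$ and $\int q\log^+q<\infty$, then $\pi^\eps\rightharpoonup\pi^*$ as $\eps\to0$.
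\item[(c)] Without this assumption, $\pi^\eps\rightharpoonup\pi^*$ as $\eps\to0$ outside a Borel set $N$ of logarithmic density zero, that is, with $\int_{N\cap(\eta,1)}\mathrm d\eps/\eps=o(\log(1/\eta))$ as $\eta\to0$.
\end{enumerate}
\end{theorem}

The entropy assumption enters only through the next estimate, which bounds the normalized excess cost
\[
\Delta(\eps):=\frac1\eps\Big(\int\|x-y\|\dd\pi^\eps-v_0\Big).
\]

\begin{theorem}\label{thm:rate}
For $\mu,\nu$ as in Theorem~\ref{thm:main} and every $\eps>0$,
\[
\Delta(\eps)\le2(d+1)^2\Big(|B_1|+\int\log^+\max\{p(x),\|x\|\}\dd\mu+\int\log^+\max\{q(y),\|y\|\}\dd\nu\Big),
\]
where $|B_1|$ is the volume of the unit ball of $\R^d$.
\end{theorem}

On the line, entropic minimizers converge without any regularity of the marginals \cite{Ley}. This is false in every higher dimension.

\begin{theorem}\label{thm:counter}
Let $d\ge2$, and let $\phi:(0,1]\to[1,\infty)$ be nonincreasing with $\phi(0+)=\infty$. There are probability measures $\mu$ on $[0,1]^d$ and $\nu$ on $[2,3]\times[0,1]^{d-1}$, and a constant $C$, such that
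\[
\mu(B_r(x))+\nu(B_r(x))\le Cr^d\phi(r)\qquad(x\in\R^d,\ 0<r\le1),
\]
and $\pi^\eps$ has no weak limit as $\eps\to0$.
\end{theorem}

\begin{remark}
For bounded $\phi$ this growth condition means that the densities are bounded, and Theorem~\ref{thm:main}(b) gives convergence. The two theorems thus determine exactly which of these growth conditions force convergence. We do not know whether the exceptional set in (c) can be removed for densities of infinite entropy.
\end{remark}

\begin{remark}
The reference kernel in \cite[Theorem 1.1]{AG} contains a further factor $e^{c\|x-y\|}$ with an unspecified constant $c$. On $\{s<t\}$ this factor equals $e^{-cs}e^{ct}$, so it can be absorbed into $\mathfrak f$ and $\mathfrak g$. Under the hypotheses of \cite{NZ}, $\pi^*$ is the entropic Monge plan of that paper, since both are the limit of $\pi^\eps$. That plan is defined by minimizing an entropy on each ray. The description \eqref{eq:form} does not require the minimum to be finite.
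\end{remark}

\subsection{Proof Sketch}

We do not expand the value $v_\eps$. For overlapping marginals, mass which moves very little or not at all contributes to $v_\eps$ at orders larger than the order $\eps$ at which selection takes place. We use instead a coarse global estimate and an exact local rigidity statement.

The global estimate is Theorem~\ref{thm:rate}. The entropic potential $\varphi$ is $1$-Lipschitz, so it is a competitor in the unregularized dual problem. Contracting $x$ towards $y$ in the Schr\"odinger equation shows that $\varphi$ grows at unit speed, up to an error $O(\eps)$, along most of a typical segment $[x,y]$. The last piece of the segment is handled by the radial monotonicity of the density of $\pi^\eps$.

When $\Delta(\eps)$ is bounded, $\pi^\eps$ mostly connects rays at distance $O(\sqrt\eps)$. We magnify the transversal variables by $\eps^{-1/2}$ around a randomly chosen ray. The limit is a random coupling $\Pi$ of $\mu_{\mathcal R}\otimes\mathcal L^{d-1}$ and $\nu_{\mathcal R}\otimes\mathcal L^{d-1}$ whose law is invariant under transversal translations. Over an active interval it has a density $a(s,\zeta)b(t,\omega)$ with respect to a Gaussian kernel. We compare $\Pi$ with its own translates, using only bounded test functions, and find that $\Pi$ itself is translation invariant. No integrability of $\log a$ or $\log b$ is needed.

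It follows that $a$ and $b$ are exponentials of linear functions in the transversal variables. We never determine the slope. The Gaussian covariance is a function of $t$ minus a function of $s$, so the slope affects only $\mathfrak f$ and $\mathfrak g$. Integrating out the transversal variables gives \eqref{eq:form}.

\subsection{Background}

The decomposition of Monge's problem into rays goes back to Sudakov and was developed in \cite{EG,CFM,TW,Amb}. Cluster points of entropic minimizers are optimal plans \cite{Leo,CDPS}, and for finitely supported marginals the limit is the optimal plan of least relative entropy \cite{CSM}. For the distance cost on the line, Di Marino and Louet \cite{DL} proved convergence under finite entropy conditions, which are removed in the revised version of Ley's paper \cite{Ley}. The splitting into active intervals and the description of a limit by a factorized density come from these two works.

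For $d\ge2$, Aryan and Ghosal \cite{AG} state a ray-wise characterization for positive continuous densities on disjoint compact sets, based on a Gaussian expansion at distance $\sqrt\eps$ from a ray. We work at the same scale. The closest result to ours is that of Nutz and Zhong \cite{NZ}, who had announced the exponent $(d-1)/2$ earlier (see the account in \cite{Ley}). They prove convergence for Lipschitz densities with disjoint compact supports, and they point out that the order constraint on each ray is essential. Under those assumptions they also expand $v_\eps$ to second order and treat $o(\eps)$-approximate minimizers. We do not extend these two results.

Selection for non-degenerate costs, a class which excludes the distance, is studied in \cite{NPPT}. Malamut and Sylvestre \cite{MS} prove that the excess cost is of order $\eps$ for infinitesimally twisted costs and marginals of finite entropy. Theorem~\ref{thm:rate} is a counterpart for Monge's cost. Gw\'o\'zd\'z \cite{Gw} disproved convergence for a specially constructed Lipschitz cost on a Cantor group. Theorem~\ref{thm:counter} also alternates between scales, but the cost is the Euclidean distance and the oscillation comes from the marginals.

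Blowing up at a random point follows the method of Alberti and M\"uller \cite{AM}. We also use the mass transport principle from percolation theory \cite{BLPS}. For uniqueness of factorized couplings without finite entropy in the case of positive kernels, see \cite{GNB}.

\subsection{Structure of the Paper}

Section~\ref{sec:prelim} sets up the potentials and the ray coordinates. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, using Theorem~\ref{thm:rate} and the rigidity theorem of Section~\ref{sec:limit}. Theorems~\ref{thm:rate} and~\ref{thm:counter} are proved in Sections~\ref{sec:rate} and~\ref{sec:counter}. Section~\ref{sec:aux} contains four lemmas which depend only on Section~\ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

Except in Section~\ref{sec:counter}, $\mu=p\dd x$ and $\nu=q\dd y$ have finite first moments. We write $n=d-1$.

\subsection{Dual Formulation}

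By Kantorovich duality, $v_0$ is the maximum of $\int u\dd(\nu-\mu)$ over $1$-Lipschitz functions $u:\R^d\to\R$. Fix a maximizer and put
\[
I(x,y):=\|x-y\|+u(x)-u(y)\ge0 .
\]
A coupling is optimal if and only if it is concentrated on $\{I=0\}$, and $\int I\dd\pi^\eps=\eps\Delta(\eps)$.

Since the cost belongs to $L^1(\mu\otimes\nu)$, the minimizer $\pi^\eps$ exists, is unique, and has a density
\[
\rho(x,y)=\exp\big((\psi(y)-\varphi(x)-\|x-y\|)/\eps\big)
\]
with respect to $\mu\otimes\nu$, for some real functions $\varphi,\psi$ depending on $\eps$ \cite[Section 4]{Nutz}. We choose versions for which
\begin{equation}\label{eq:schr}
\int\rho(x,y)\,\nu(\mathrm dy)=1\ \text{ for all }x\in\R^d,\qquad\int\rho(x,y)\,\mu(\mathrm dx)=1\ \text{ for all }y\in\R^d .
\end{equation}
By the triangle inequality, these versions are finite and $1$-Lipschitz on $\R^d$.

\subsection{Transport Rays}\label{sec:rays}

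The facts in this subsection are classical \cite{CFM,Amb,BC}. We recall the arguments because our supports are arbitrary. A \emph{transport ray} is a maximal nondegenerate segment, possibly unbounded, along which $u$ increases at unit speed. Let
\[
\ell_+(x):=\sup\{\|y-x\|:I(x,y)=0\},\qquad\ell_-(x):=\sup\{\|y-x\|:I(y,x)=0\}.
\]
These functions are upper semicontinuous. Set $\mathcal T_\delta:=\{\min(\ell_-,\ell_+)\ge\delta\}$ and $\mathcal T:=\bigcup_{\delta>0}\mathcal T_\delta$. Then $\mathcal T$ is the union of the relative interiors of the rays. By the equality case of the triangle inequality, each $x\in\mathcal T$ lies on exactly one ray, whose direction we call $e(x)$.

If $e$ is a unit vector and $I(x,x+\delta e)=0$, then for all $h\in\R^d$
\begin{equation}\label{eq:lower}
u(x+h)\ge u(x)+\delta-\|\delta e-h\|\ge u(x)+\inner eh-\frac{\|h\|^2}{2\delta}.
\end{equation}
With the symmetric upper bound this gives $|u(x+h)-u(x)-\inner{e(x)}h|\le\|h\|^2/(2\delta)$ for $x\in\mathcal T_\delta$. Comparing these expansions at two points shows that $e$ is $(3/\delta)$-Lipschitz on $\mathcal T_\delta$.

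The endpoints of rays form a Lebesgue null set. Indeed, let $D$ be a bounded Borel set on which $\ell_-=0$, $\ell_+\ge\delta$ and $u$ is differentiable. By \eqref{eq:lower}, $\inner{\nabla u(x)-\nabla u(x')}{x-x'}\ge-\|x-x'\|^2/\delta$ on $D$. For $0<t<\delta/2$ the image of $D$ under $x\mapsto x+t\nabla u(x)$ therefore has measure at least $2^{-d}|D|$. These images are disjoint, since $\ell_-=t$ on the $t$-th one, and they lie in a bounded set. Hence $|D|=0$. Terminal endpoints are treated in the same way.

For a hyperplane $H=\{x_i=r\}$ with $r\in\mathbb Q$ and a rational $\delta>0$, consider
\[
\{z\in H\cap\mathcal T_\delta:\ \|z\|\le1/\delta,\ |e_i(z)|\ge\delta\}.
\]
Every ray meets one of these sets. Enumerate them, and delete from each the points whose ray meets an earlier one. We obtain countably many bounded Borel sets $Z$, the \emph{sections}, such that each ray meets exactly one section, in exactly one point.

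When working with one section $Z\subset H$, we move the origin into $H$ and identify $H$ with $\R^n$. Extend $e|_Z$ to a Lipschitz map $\chi:\R^n\to\R^d$ and put
\[
\Psi(s,z):=z+s\chi(z),\qquad\Omega:=\{(s,z):z\in Z,\ -\ell_-(z)<s<\ell_+(z)\}.
\]
The locally Lipschitz map $\Psi$ is a Borel isomorphism of $\Omega$ onto the \emph{cluster} $T:=\Psi(\Omega)$. The clusters partition $\mathcal T$.

\subsection{Restriction of Measures to Transport Rays}\label{sec:restriction}

By the area formula, $\mu|_T$ is the image under $\Psi$ of $\hat p\dd s\dd z$, where $\hat p:=\1_\Omega\,(p\circ\Psi)\,|\det D\Psi|$. Define $\hat q$ likewise. For the ray $\mathcal R$ through $z\in Z$ we set
\[
\mu_{\mathcal R}=\mu_z:=\hat p(s,z)\dd s,\qquad\nu_{\mathcal R}=\nu_z:=\hat q(t,z)\dd t .
\]
We do not normalize these measures, as this would not affect \eqref{eq:form}. ``Almost every ray'' means Lebesgue almost every point of every section.

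Let $\pi$ be optimal. Since endpoints are negligible, $\pi$-almost every pair either satisfies $x=y\notin\mathcal T$ or lies in the interior of one ray, with $u(x)\le u(y)$. So $\pi$ is the identity coupling outside $\mathcal T$, and in the coordinates of a cluster it reads $\pi_z(\mathrm ds,\mathrm dt)\,\delta_z(\mathrm dw)\dd z$. Here $\pi_z=\pi_{\mathcal R}$ couples $\mu_z$ with $\nu_z$ and is concentrated on $\{s\le t\}$.

Let $\kappa$ be any coupling of finite atomless measures $\mu_0,\nu_0$ on $\R$ which is concentrated on $\{s\le t\}$. Then
\begin{equation}\label{eq:flux}
\kappa(s<r<t)=F(r):=\mu_0((-\infty,r))-\nu_0((-\infty,r)).
\end{equation}
Apply this to a countable dense subset of $\{F=0\}$. For $\kappa$-almost every $(s,t)$, no zero of $F$ lies strictly between $s$ and $t$. The components $J$ of $\{F>0\}$, which are the active intervals, have countably many endpoints. Hence $\kappa$ is the identity coupling on $\{F=0\}$, and $\kappa|_{J\times J}$ couples $\mu_0|_J$ with $\nu_0|_J$ for every $J$.

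\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The main step is to identify limits along which the excess cost is of order $\eps$.

\begin{lemma}\label{lem:main}
Suppose that $\eps_k\to0$, $\sup_k\Delta(\eps_k)<\infty$ and $\pi^{\eps_k}\rightharpoonup\pi$. Then $\pi$ is optimal and has the form \eqref{eq:form} on every active interval of almost every ray.
\end{lemma}

We first deduce the theorem. By Section~\ref{sec:restriction} and Lemma~\ref{lem:unique}, at most one optimal plan satisfies \eqref{eq:form}. Lemma~\ref{lem:average} gives $\liminf_{\eps\to0}\Delta(\eps)\le d$. Since $\Gamma(\mu,\nu)$ is weakly compact, Lemma~\ref{lem:main} shows that such a plan exists. This proves (a). It also shows that $\pi^{\eps_k}\rightharpoonup\pi^*$ whenever $\eps_k\to0$ and $\Delta(\eps_k)$ is bounded. Together with Theorem~\ref{thm:rate}, this proves (b).

For (c), let $\mathsf d$ metrize weak convergence. By what we have just shown, there are $\eta_m\downarrow0$ such that $\mathsf d(\pi^\eps,\pi^*)\le1/m$ whenever $\eps\le\eta_m$ and $\Delta(\eps)\le m$. Put
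\[
N:=\bigcup_m\{\eps\in(\eta_{m+1},\eta_m]:\Delta(\eps)>m\}.
\]
Convergence holds outside $N$. For each $m$ we have $\Delta>m$ on $N\cap(0,\eta_m]$, so the upper logarithmic density of $N$ is at most $d/m$ by Lemma~\ref{lem:average}. It is therefore zero. \qed

\subsection{Proof of Lemma~\ref{lem:main}}

We have $\int I\dd\pi\le\liminf_k\eps_k\Delta(\eps_k)=0$, so $\pi$ is optimal. Fix a section $Z$ with cluster $T$. Let $\hat\pi_k$ be the measure $\pi^{\eps_k}|_{T\times T}$ written in the coordinates $x=\Psi(s,z)$, $y=\Psi(t,w)$.

The marginals of $\pi^{\eps_k}$ do not depend on $k$. By Lusin's theorem, the weak convergence therefore survives applying a fixed Borel map to each of the two variables. Thus
\begin{equation}\label{eq:hat}
\hat\pi_k\rightharpoonup\pi_z(\mathrm ds,\mathrm dt)\,\delta_z(\mathrm dw)\dd z .
\end{equation}
For the sets $T^\eta\uparrow T$ of Lemma~\ref{lem:label}, Markov's inequality gives
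\[
\hat\pi_k(\|z-w\|>R\sqrt{\eps_k})\le(\mu+\nu)(T\setminus T^\eta)+C_\eta\Delta(\eps_k)/R^2 .
\]
Consequently
\begin{equation}\label{eq:tight}
\lim_{R\to\infty}\sup_k\hat\pi_k(\|z-w\|>R\sqrt{\eps_k})=0 .
\end{equation}

\emph{Step 1: blow-up.} Let $E:=\R\times\R^n$, with points $\sx=(s,\zeta)$ and $\sy=(t,\omega)$. Let $\mathcal M$ be the Polish space of Radon measures on $E^2$ with the vague topology. For $h\in\R^n$ write $\sx+h=(s,\zeta+h)$, and let $\tau_h\Pi$ be the image of $\Pi\in\mathcal M$ under $(\sx,\sy)\mapsto(\sx-h,\sy-h)$. For $z\in\R^n$ define $\Pi^z_k\in\mathcal M$ by
\[
\int\Phi\dd\Pi^z_k:=\eps_k^{-n/2}\int\Phi\Big(s,\frac{z'-z}{\sqrt{\eps_k}},t,\frac{w'-z}{\sqrt{\eps_k}}\Big)\dd\hat\pi_k(s,z',t,w').
\]
Its marginals are dominated by
\[
\mu^z_k:=\hat p(s,z+\sqrt{\eps_k}\zeta)\dd s\dd\zeta,\qquad\nu^z_k:=\hat q(t,z+\sqrt{\eps_k}\omega)\dd t\dd\omega .
\]
By the Lebesgue differentiation theorem for $L^1(\R)$-valued functions, for almost every $z$ these converge vaguely to $\mu_z\otimes\mathcal L^n$ and $\nu_z\otimes\mathcal L^n$.

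Let $O$ be an open ball containing $\overline Z$. Since $\int\Pi_k^z(\|\zeta\|\le R)\dd z\le(2R)^n$, the measures $\mathrm dz\,\delta_{\Pi^z_k}(\mathrm d\Pi)$ on $O\times\mathcal M$ are tight. Along a subsequence they converge weakly to a measure $\mathrm dz\,P_z(\mathrm d\Pi)$, where each $P_z$ is a probability measure. We check that $P_z$ satisfies the hypotheses of Theorem~\ref{thm:rigid} for almost every $z\in Z$.

\emph{Step 2: stationarity.} We have $\tau_h\Pi^z_k=\Pi_k^{z+\sqrt{\eps_k}h}$. For $g\in C_c(O)$ and $G\in C_b(\mathcal M)$ it follows that
\[
\int g(z)G(\tau_h\Pi^z_k)\dd z=\int g(z-\sqrt{\eps_k}h)G(\Pi^z_k)\dd z .
\]
In the limit, almost every $P_z$ is invariant under $\tau_h$ for all rational $h$, and hence for all $h$.

\emph{Step 3: Gibbs structure.} For almost every $z$, the measure $P_z$ is concentrated on the cluster points of $(\Pi^z_k)_k$. This is a standard property of Young measures. To see it, take $U$ from a countable base of $\mathcal M$ and let $D$ be the set of $z\in O$ with $\Pi^z_k\notin U$ for all $k\ge m$. For open $V$ with $D\subset V\subset O$, the portmanteau theorem gives $\int_VP_z(U)\dd z\le|V\setminus D|$. So $P_z(U)=0$ almost everywhere on $D$, and there are only countably many pairs $(U,m)$.

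Now let $z\in Z$ be as in Lemma~\ref{lem:expansion}. Put $x_k=\Psi(s,z+\sqrt{\eps_k}\zeta)$, $y_k=\Psi(t,z+\sqrt{\eps_k}\omega)$ and
\[
K_k(\sx,\sy):=\exp\Big(-\frac{\|y_k-x_k\|-\inner{\chi(z)}{y_k-x_k}}{\eps_k}\Big)\le1 .
\]
We have $\Pi^z_k=\eps_k^{n/2}\rho(x_k,y_k)\,\mu^z_k\otimes\nu^z_k$, and $\rho(x_k,y_k)/K_k$ is a continuous function of $\sx$ times a continuous function of $\sy$. So $\Pi_k^z$ is $K_k$ times a product of Radon measures. By Lemma~\ref{lem:expansion}, $K_k$ converges locally uniformly on $\{s<t\}$ to a kernel of the form \eqref{eq:K}. Hence $P_z$-almost every $\Pi$ is a Gibbs limit in the sense of Definition~\ref{def:gibbs}, with $\mu_0=\mu_z$ and $\nu_0=\nu_z$. In particular its marginals are at most $\mu_z\otimes\mathcal L^n$ and $\nu_z\otimes\mathcal L^n$.

\emph{Step 4: no mass is lost.} Take nonnegative $f\in C_c(\R^2)$, $\beta\in C_c(\R^n)$ and $g\in C_c(O)$. Let $\vartheta\in C_c(\R^n)$ be radially nonincreasing and equal to $1$ on the unit ball. The functional
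\[
G_R(\Pi):=\int f(s,t)\beta(\zeta)\vartheta((\omega-\zeta)/R)\dd\Pi
\]
is continuous on $\mathcal M$. The functions $z\mapsto G_R(\Pi^z_k)$ are uniformly integrable, being bounded by $\|f\|_\infty\int\beta(\zeta)\,\mu_{z+\sqrt{\eps_k}\zeta}(\R)\dd\zeta$, which converges in $L^1(\mathrm dz)$. By Fubini's theorem,
\[
\iint g(z)G_R\dd P_z\dd z=\lim_k\int f(s,t)\,\vartheta\Big(\frac{w'-z'}{R\sqrt{\eps_k}}\Big)\Big[\int g(z'-\sqrt{\eps_k}\zeta)\beta(\zeta)\dd\zeta\Big]\dd\hat\pi_k .
\]
Let $R\to\infty$ and use \eqref{eq:hat} and \eqref{eq:tight}. We find that, for almost every $z$, the mean under $P_z$ of the $(s,t,\zeta)$-marginal of $\Pi$ is $\pi_z\otimes\mathcal L^n$. By the same argument this holds for the $(s,t,\omega)$-marginal.

The two bounds on the marginals in Step 3 are thus equalities in the mean, and so they are equalities almost surely. Also $\Pi$ is almost surely concentrated on $\{s\le t\}$. Theorem~\ref{thm:rigid} now applies with $\kappa=\pi_z$ and gives \eqref{eq:form}. \qed

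\section{Limit Theory of Rescaled Plans}\label{sec:limit}

We keep the notation $E,\mathcal M,\tau_h$ from Step 1 above and put $Q:=[0,1)^n$. Let $\mu_0,\nu_0$ be finite atomless measures on $\R$, and let $\bar\mu:=\mu_0\otimes\mathcal L^n$ and $\bar\nu:=\nu_0\otimes\mathcal L^n$. Let $L_0$ be a linear isomorphism from $\R^n$ onto a Euclidean space, and let $S$ be a symmetric operator on that space. Set $L_s:=(\mathrm{Id}+sS)L_0$ and
\begin{equation}\label{eq:K}
K(\sx,\sy):=\exp\Big(-\frac{\|L_t\omega-L_s\zeta\|^2}{2(t-s)}\Big)\1_{\{s<t\}} .
\end{equation}

\begin{definition}\label{def:gibbs}
A \emph{Gibbs limit} is a vague limit of measures $\Pi_k=K_k\,\alpha_k\otimes\beta_k$ on $E^2$ with the following properties. The measures $\alpha_k,\beta_k$ are Radon, $0\le K_k\le1$, and $K_k\to K$ locally uniformly on $\{s<t\}$. The marginals of $\Pi_k$ are dominated by measures $\mu_k,\nu_k$ which converge vaguely to $\bar\mu,\bar\nu$.
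\end{definition}

\begin{theorem}\label{thm:rigid}
Let $\Pi$ be a random element of $\mathcal M$ whose law is invariant under every $\tau_h$. Suppose that almost surely $\Pi$ is a Gibbs limit, has marginals $\bar\mu,\bar\nu$, and is concentrated on $\{s\le t\}$. Define $\kappa(\cdot):=\E\,\Pi((s,t)\in\cdot\,,\ \zeta\in Q)$. Then for every active interval $J$ of $(\mu_0,\nu_0)$ there are Borel $\mathfrak f,\mathfrak g:J\to\R$ with
\[
\kappa=e^{\mathfrak f(s)+\mathfrak g(t)}(t-s)_+^{n/2}\,\mu_0\otimes\nu_0\quad\text{on }J\times J .
\]
\end{theorem}

We use the mass transport principle in the following form. Let $\Xi(\Pi,\sx,\sy)\ge0$ be measurable, with $\Xi(\tau_j\Pi,\sx-j,\sy-j)=\Xi(\Pi,\sx,\sy)$ for $\Pi$-almost every $(\sx,\sy)$ and all $j\in\mathbb Z^n$. Then
\begin{equation}\label{eq:mtp}
\E\int\1_Q(\zeta)\,\Xi\dd\Pi=\E\int\1_Q(\omega)\,\Xi\dd\Pi .
\end{equation}
To prove this, split the left side according to the cube $Q+j$ containing $\omega$, and translate the $j$-th term by $-j$.

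In particular $\kappa$ couples $\mu_0$ with $\nu_0$. Fix an active interval $J$ and let $E_J:=J\times\R^n$. By Section~\ref{sec:restriction} and stationarity, $\Pi$ almost surely moves no mass between $E_J$ and its complement. So $\Pi_J:=\Pi|_{E_J\times E_J}$ has marginals $\bar\mu|_{E_J}$ and $\bar\nu|_{E_J}$. The theorem rests on three lemmas, which we prove afterwards.

\begin{lemma}\label{lem:cross}
Almost surely, $\Pi(s<r<t)>0$ for every $r\in J$.
\end{lemma}

\begin{lemma}\label{lem:factor}
Almost surely there are Borel functions $a,b:E_J\to(0,\infty)$ such that
\[
\Pi_J=a(\sx)b(\sy)\bar K(\sx,\sy)\,\bar\mu\otimes\bar\nu,\qquad
\bar K(\sx,\sy):=\exp\Big(-\frac{\inner{L_s(\omega-\zeta)}{L_t(\omega-\zeta)}}{2(t-s)}\Big)\1_{\{s<t\}} .
\]
\end{lemma}

\begin{lemma}\label{lem:invariant}
Almost surely, $\tau_h\Pi_J=\Pi_J$ for every $h\in\R^n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
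Fix an outcome for which the lemmas hold. The kernel $\bar K$ is translation invariant, so for each $h$
\[
\frac{a(\sx)}{a(\sx+h)}=\frac{b(\sy+h)}{b(\sy)}\qquad\text{for $\bar\mu\otimes\bar\nu$-a.e. }(\sx,\sy)\in E_J^2\text{ with }s<t .
\]
For $r\in J$, both $\mu_0(J\cap(-\infty,r))$ and $\nu_0(J\cap(r,\infty))$ are at least $F(r)>0$, by \eqref{eq:flux}. Hence the left side on $\{s<r\}$ and the right side on $\{t>r\}$ are almost everywhere equal to one constant. This constant does not depend on $r$. Its logarithm is an additive measurable function of $h$, and therefore a linear form $\lambda(h)$. By Fubini's theorem,
\[
a(s,\zeta)=a_0(s)e^{-\lambda(\zeta)},\qquad b(t,\omega)=b_0(t)e^{\lambda(\omega)}
\]
almost everywhere, with $a_0,b_0$ positive and finite.

Let $\kappa_\Pi:=\Pi_J((s,t)\in\cdot\,,\ \zeta\in Q)$. Let $S_1,\dots,S_n$ be the eigenvalues of $S$, and let $\xi_i$ be the coordinates of $L_0(\omega-\zeta)$ in an orthonormal eigenbasis. Write $\lambda(\omega-\zeta)=\sum_i\lambda_i\xi_i$. On $\{s<t\}$, the density of $\kappa_\Pi$ with respect to $\mu_0\otimes\nu_0$ is a constant times
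\[
a_0(s)b_0(t)\prod_{i=1}^n\int_\R\exp\Big(\lambda_i\xi_i-\frac{(1+sS_i)(1+tS_i)}{2(t-s)}\,\xi_i^2\Big)\dd\xi_i .
\]
Since $\kappa_\Pi$ is finite, $(1+sS_i)(1+tS_i)>0$ for almost every such $(s,t)$. The variance of the $i$-th Gaussian is
\[
\frac{t-s}{(1+sS_i)(1+tS_i)}=\frac t{1+tS_i}-\frac s{1+sS_i}.
\]
The $i$-th integral is thus a constant times
\[
\frac{(t-s)^{1/2}}{|1+sS_i|^{1/2}|1+tS_i|^{1/2}}\,
\exp\Big(\frac{\lambda_i^2}2\,\frac t{1+tS_i}-\frac{\lambda_i^2}2\,\frac s{1+sS_i}\Big),
\]
and $\kappa_\Pi$ has the asserted form. Its marginals are $\mu_0|_J$ and $\nu_0|_J$, by \eqref{eq:mtp} applied to the fixed invariant measure $\Pi_J$. By Lemma~\ref{lem:unique}, $\kappa_\Pi$ does not depend on the outcome. It therefore equals its mean $\kappa|_{J\times J}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cross}}

Let $r_1<r_2$ be rationals with $\mu_0((-\infty,r_1))>\nu_0((-\infty,r_2])$. The event $\mathcal A:=\{\Pi(s<r_1,\ t>r_2)=0\}$ is translation invariant. By \eqref{eq:mtp},
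\begin{align*}
\mathbb P(\mathcal A)\,\mu_0((-\infty,r_1))&=\E\big[\1_{\mathcal A}\,\Pi(s<r_1,\ \zeta\in Q)\big]\le\E\big[\1_{\mathcal A}\,\Pi(t\le r_2,\ \zeta\in Q)\big]\\
&=\E\big[\1_{\mathcal A}\,\Pi(t\le r_2,\ \omega\in Q)\big]=\mathbb P(\mathcal A)\,\nu_0((-\infty,r_2]).
\end{align*}
So $\mathbb P(\mathcal A)=0$. The measures are atomless and $F>0$ on $J$, so every $r\in J$ lies between two such rationals. \qed

\subsection{Proof of Lemma~\ref{lem:factor}}

Fix an outcome as in Lemma~\ref{lem:cross} and a sequence as in Definition~\ref{def:gibbs}. For $r\in J$ choose a bounded open interval $U_r\ni r$ and bounded open sets $V_r,W_r\subset E$ with
\[
\Pi(V_r\times W_r)>0,\qquad\overline{V_r}\subset\{s<\inf U_r\},\qquad\overline{W_r}\subset\{t>\sup U_r\}.
\]
Since $K_k\le1$, we have $\liminf_k\alpha_k(V_r)\beta_k(W_r)>0$. If $U_r$ meets $U_{r'}$, then $K_k$ is bounded away from zero on $V_r\times W_{r'}$ for large $k$, so $\limsup_k\alpha_k(V_r)\beta_k(W_{r'})<\infty$. In that case $\alpha_k(V_r)/\alpha_k(V_{r'})$ is bounded for large $k$. As $J$ is connected, this ratio is eventually bounded for any $r,r'\in J$. Multiplying $\alpha_k$ and dividing $\beta_k$ by a constant, we may assume that for each $r$ both $\alpha_k(V_r)$ and $\beta_k(W_r)$ eventually stay in a compact subset of $(0,\infty)$.

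Let $D\subset U_r\times\R^n$ be bounded and open. For large $k$ we have $K_k\ge c>0$ on $D\times W_r$, and hence $c\,\beta_k(W_r)\,\alpha_k|_D\le\mu_k|_D$. A symmetric bound holds for $\beta_k|_D$. Along a subsequence, $\alpha_k\to a\bar\mu$ and $\beta_k\to b\bar\nu$ vaguely on $E_J$, with locally bounded $a,b\ge0$.

It follows that $\Pi_J=abK\,\bar\mu\otimes\bar\nu$ on the open set $\{s<t\}$. Since $K_k\le1$, we also have $\Pi_J\le ab\,\bar\mu\otimes\bar\nu$ on all of $E_J^2$. Thus $\Pi_J$ does not charge $\{s=t\}$, and the formula holds on $E_J^2$. The marginals of $\Pi_J$ force $a,b>0$ almost everywhere. Finally, the symmetry of $S$ gives
\[
\frac{\|L_t\omega-L_s\zeta\|^2}{t-s}=\frac{\inner{L_s(\omega-\zeta)}{L_t(\omega-\zeta)}}{t-s}+\inner{SL_0\omega}{L_t\omega}-\inner{SL_0\zeta}{L_s\zeta},
\]
and the last two terms can be absorbed into $b$ and $a$. \qed

\subsection{Proof of Lemma~\ref{lem:invariant}}

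Fix $h$. By Lemma~\ref{lem:factor}, $\tau_h\Pi_J=e^{B(\sy)-A(\sx)}\,\Pi_J$, where
\[
A(\sx):=\log\frac{a(\sx)}{a(\sx+h)},\qquad B(\sy):=\log\frac{b(\sy+h)}{b(\sy)} .
\]
These functions are determined by $\Pi$. Indeed, let $\varrho_\Pi$ be a density of $\Pi_J$ with respect to $\bar K\,\bar\mu\otimes\bar\nu$ which is jointly measurable in $(\Pi,\sx,\sy)$. For almost every $\sx$, the number $A(\sx)$ is the almost everywhere constant value of $\sy\mapsto\log(\varrho_\Pi(\sx,\sy)/\varrho_\Pi(\sx+h,\sy))$ on $E_J\cap\{t>s\}$, a set of positive $\bar\nu$-measure. So $A=A_\Pi$ has a jointly measurable version, and $A_{\tau_j\Pi}(\sx-j)=A_\Pi(\sx)$ almost everywhere. The same holds for $B$.

Let $\Theta:=1+\tanh$. The measures $\Pi_J$ and $e^{B-A}\Pi_J$ have the same marginals, so
\begin{align*}
\E\int\1_Q(\zeta)\,\Theta(A(\sx))\dd\Pi_J&=\E\int\1_Q(\zeta)\,\Theta(A(\sx))\,e^{B-A}\dd\Pi_J,\\
\E\int\1_Q(\omega)\,\Theta(B(\sy))\dd\Pi_J&=\E\int\1_Q(\omega)\,\Theta(B(\sy))\,e^{B-A}\dd\Pi_J .
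\end{align*}
All four terms are finite. By \eqref{eq:mtp} we may replace $\1_Q(\omega)$ with $\1_Q(\zeta)$ on both sides of the second line. Subtracting gives
\[
\E\int\1_Q(\zeta)\,\big(\Theta(B)-\Theta(A)\big)\big(e^{B-A}-1\big)\dd\Pi_J=0 .
\]
Where $\zeta\in Q$, the integrand is positive unless $A(\sx)=B(\sy)$. By stationarity, almost surely $A(\sx)=B(\sy)$ holds $\Pi_J$-almost everywhere, that is, $\tau_h\Pi_J=\Pi_J$. This holds simultaneously for all rational $h$, and so for all $h$ by continuity. \qed

\section{Proof of Theorem~\ref{thm:rate}}\label{sec:rate}

Fix $\eps$ and set
\[
G(x,y):=\big(\|x-y\|+\varphi(x)-\varphi(y)\big)/\eps .
\]
Since $\varphi$ is $1$-Lipschitz, $G\ge0$ and $\int\varphi\dd(\nu-\mu)\le v_0$. Hence
\begin{equation}\label{eq:DG}
\Delta(\eps)\le\int G\dd\pi^\eps=\int_0^\infty\pi^\eps(G>k)\dd k .
\end{equation}
Fix $k>0$, $M\ge1$ and $r\in(0,1)$. Let $B$ be the closed ball of radius $M$ about the origin, and put
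\[
D:=\{(x,y)\in B\times B:\ p(x)\le M,\ q(y)\le M\},\qquad x_r:=y+r(x-y).
\]
We split $D\cap\{G>k\}$ according to whether $G(x,x_r)>k$.

\emph{The segment from $x$ to $x_r$.} Since $x_r\in[x,y]$, we have $e^{G(x,x_r)}\rho(x,y)=\rho(x_r,y)$. For fixed $y\in B$, the map $x\mapsto x_r$ sends $B$ into $B$ and has Jacobian $r^d$. Using \eqref{eq:schr},
\[
\int_De^{G(x,x_r)}\dd\pi^\eps\le M\int_B\int_B\rho(x_r,y)\dd x\,\nu(\mathrm dy)\le Mr^{-d}\int_B\int\rho(x',y)\,\nu(\mathrm dy)\dd x'=M|B|r^{-d}.
\]
Therefore
\begin{equation}\label{eq:first}
\pi^\eps\big(D\cap\{G(x,x_r)>k\}\big)\le M|B|\,r^{-d}e^{-k}.
\end{equation}

\emph{The segment from $x_r$ to $y$.} Let $\Sigma:=\{(x,y):G(x,x_r)\le k<G(x,y)\}$. Fix $x\in B$ and a unit vector $\theta$. The function $\ell\mapsto G(x,x+\ell\theta)$ is continuous and nondecreasing, and it vanishes at $0$. So the set of $\ell$ with $(x,x+\ell\theta)\in\Sigma$ is empty or an interval $((1-r)\ell_1,\ell_1]$. Because $\psi$ is $1$-Lipschitz and $B$ is convex, $f(\ell):=\rho(x,x+\ell\theta)\1_B(x+\ell\theta)$ is nonincreasing. Thus
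\[
\int_{(1-r)\ell_1}^{\ell_1}f(\ell)\ell^{d-1}\dd\ell\le\big(1-(1-r)^d\big)\int_0^{\ell_1}f(\ell)\ell^{d-1}\dd\ell\le rd\int_0^\infty f(\ell)\ell^{d-1}\dd\ell .
\]
Integrating over $\theta$ and $x$, and using \eqref{eq:schr} again, we obtain
\begin{equation}\label{eq:second}
\pi^\eps(D\cap\Sigma)\le Mrd\int\int_B\rho(x,y)\dd y\,\mu(\mathrm dx)=M|B|\,rd .
\end{equation}

Now take $c:=2(d+1)^2$, $r=e^{-k/(d+1)}$ and $M=e^{k/c}$. Since $M|B|=|B_1|M^{d+1}$, the bounds \eqref{eq:first} and \eqref{eq:second} give
\begin{align*}
\pi^\eps(G>k)\le{}&(d+1)|B_1|\,e^{-k/(2(d+1))}\\
&+\mu\big(\log^+\max\{p(x),\|x\|\}>k/c\big)+\nu\big(\log^+\max\{q(y),\|y\|\}>k/c\big).
\end{align*}
Inserting this into \eqref{eq:DG} proves the theorem. \qed

\section{Proof of Theorem~\ref{thm:counter}}\label{sec:counter}

Let $\alpha$ and $\beta$ be uniform on $[0,1]$ and $[2,3]$. To a probability measure $\sigma$ on $[0,1]$ we associate the marginals $\mu=\alpha\otimes\sigma^{\otimes n}$ and $\nu=\beta\otimes\sigma^{\otimes n}$. The function $u(x)=x_1$ is a Kantorovich potential. Let $\kappa^\eps[\sigma]$ be the law of $(x_1,y_1)$ under $\pi^\eps$.

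If $\sigma$ has a bounded density, Theorem~\ref{thm:main}(b) shows that $\kappa^\eps[\sigma]$ converges to a coupling $\kappa^*=e^{\mathfrak f(s)+\mathfrak g(t)}(t-s)^{n/2}\alpha\otimes\beta$ of $\alpha$ and $\beta$. By Lemma~\ref{lem:unique}, $\kappa^*$ does not depend on $\sigma$. It differs from $\alpha\otimes\beta$, because $\log(t-s)$ is not a function of $s$ plus a function of $t$.

We also use the stability theorem of \cite{GNB}: for a fixed $\eps>0$, a continuous cost and marginals in a fixed compact subset of $\R^d$, the entropic minimizer is weakly continuous in the marginals. In particular $\sigma\mapsto\kappa^\eps[\sigma]$ is weakly continuous.

\emph{Construction.} Let $C_1=[0,1]$. Suppose that $C_{k-1}$ is a finite union of disjoint closed intervals of equal length, and let $\sigma_{k-1}$ be uniform on it. Choose $\eps'_k<1/k$ with $\mathsf d(\kappa^{\eps_k'}[\sigma_{k-1}],\kappa^*)<1/k$, where $\mathsf d$ metrizes weak convergence. Cut the intervals of $C_{k-1}$ into half-open cells of a common length $h_k$, so small that $\phi(h_k)\ge(k!)^n$ and
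\begin{equation}\label{eq:close}
\mathsf d(\kappa^{\eps_k'}[\sigma'],\kappa^*)<1/k\quad\text{whenever }W_1(\sigma',\sigma_{k-1})\le h_k .
\end{equation}
Let $C_k$ consist of the initial closed subinterval of length $h_k/k$ of each cell.

The measure $\sigma_k$ has density $k!$ on $C_k$. The sequence converges weakly to a measure $\sigma$ on $\bigcap_kC_k$ which agrees with $\sigma_{k-1}$ on each cell of length $h_k$. Let $\mu,\nu$ be the marginals associated with $\sigma$. By \eqref{eq:close}, $\kappa^{\eps_k'}[\sigma]\rightharpoonup\kappa^*$.

If $h_{k+1}\le r\le h_k$, the cells of length $h_{k+1}$ which meet a given interval of length $2r$ lie in an interval of length $4r$. The given interval therefore has $\sigma$-measure at most $4r\,k!$. So each marginal gives a ball of radius $r$ mass at most $2r(4r\,k!)^n\le Cr^d\phi(r)$. Radii $r\ge h_2$ are covered by enlarging $C$.

\emph{A second cluster point.} Let $\eps_k:=h_k^2/k$. The set $C_k^n$ consists of $m$ cubes of side $h_k/k$, each of $\sigma^{\otimes n}$-measure $1/m$. Numbering the intervals of $C_k$ in order indexes these cubes by points $j\in\mathbb Z^n$, and cubes $j$ and $j'$ are at distance at least $h_k\|j-j'\|/2$.

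For $x=(s,z)$ and $y=(t,w)$ in the supports of $\mu$ and $\nu$,
\[
I(x,y)=\frac{\|z-w\|^2}{\|x-y\|+t-s}
\]
is comparable to $\|z-w\|^2$, with constants depending only on $d$. Thus $I/\eps_k\le C/k$ if $z$ and $w$ lie in the same cube, and $I/\eps_k\ge ck\|j-j'\|^2$ if they lie in cubes $j$ and $j'$. Put
\[
\gamma_k:=m\,\1_{\{z,w\text{ in the same cube}\}}\,\mu\otimes\nu\in\Gamma(\mu,\nu),\qquad R_k:=m\,e^{-I/\eps_k}\,\mu\otimes\nu .
\]
Then $\|R_k-\gamma_k\|_{TV}\le C/k+\sum_{j\ne0}e^{-ck\|j\|^2}\to0$. Let $\bar R_k$ be $R_k$ normalized to mass one. The plan $\pi^{\eps_k}$ minimizes $\mathsf H(\cdot\mid\bar R_k)$ on $\Gamma(\mu,\nu)$, so
\[
\mathsf H(\pi^{\eps_k}\mid\bar R_k)\le\mathsf H(\gamma_k\mid\bar R_k)=\int\frac I{\eps_k}\dd\gamma_k+\log R_k(\R^{2d})\longrightarrow0 .
\]
By Pinsker's inequality, $\|\pi^{\eps_k}-\gamma_k\|_{TV}\to0$. Under $\gamma_k$ the pair $(x_1,y_1)$ has law $\alpha\otimes\beta$. Hence $\kappa^{\eps_k}[\sigma]\rightharpoonup\alpha\otimes\beta\ne\kappa^*$, and $\pi^\eps$ does not converge. \qed

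\section{Auxiliary Results}\label{sec:aux}

The first lemma uses the block approximation of \cite{CDPS}; see also \cite{CPT}.

\begin{lemma}\label{lem:average}
The function $\Delta$ is Borel, and there is $C<\infty$ such that for $0<\eta\le1$
\[
\int_\eta^1\Delta(\eps)\,\frac{\mathrm d\eps}\eps\le d\log(1/\eta)+C .
\]
\end{lemma}

\begin{proof}
For $\beta>0$ let $\Phi(\beta):=\min_{\pi\in\Gamma(\mu,\nu)}\{\beta\int I\dd\pi+\mathsf H(\pi\mid\mu\otimes\nu)\}\ge0$. This function is concave, and $\int I\dd\pi^{1/\beta}=\Delta(1/\beta)/\beta$ is a supergradient at $\beta$. So $\Delta(1/\beta)/\beta$ is monotone, and the integral in the statement equals $\Phi(1/\eta)-\Phi(1)$.

Partition $\R^d$ into the grid cubes $D_i$ of side $1/m$, where $m=\lceil1/\eta\rceil$. For an optimal plan $\pi$ put
\[
\gamma:=\sum_{i,j}\pi(D_i\times D_j)\,\frac{\mu|_{D_i}}{\mu(D_i)}\otimes\frac{\nu|_{D_j}}{\nu(D_j)}\in\Gamma(\mu,\nu),
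\]
omitting terms of zero mass. Then $\int I\dd\gamma\le2\sqrt d/m$, and
\[
\mathsf H(\gamma\mid\mu\otimes\nu)\le-\sum_i\mu(D_i)\log\mu(D_i)\le d\log m+C_\mu .
\]
Here $C_\mu$ is the entropy of $\mu$ on the unit grid, which is finite because $\mu$ has a first moment. Thus $\Phi(1/\eta)\le d\log(1/\eta)+C$.
\end{proof}

\begin{lemma}\label{lem:label}
Let $T$ be a cluster and $T^\eta:=\{\Psi(s,z)\in\mathcal T_\eta:(s,z)\in\Omega,\ |s|\le1/\eta\}$, so that $T^\eta\uparrow T$ as $\eta\downarrow0$. There is $C_\eta<\infty$ such that
\[
\|z-w\|^2\le C_\eta\,I(x,y)\qquad\text{for all }x=\Psi(s,z),\ y=\Psi(t,w)\text{ in }T^\eta .
\]
\end{lemma}

\begin{proof}
Let $x^-=x-\eta e(x)$ and $y^+=y+\eta e(y)$. Choose a unit vector $\theta$ with $\inner\theta{y^+-x^-}=\|y^+-x^-\|$. Then
\[
2\eta+\|y-x\|-I(x,y)=u(y^+)-u(x^-)\le\inner\theta{\eta e(x)+(y-x)+\eta e(y)},
\]
which rearranges to
\[
\tfrac\eta2\|e(x)-\theta\|^2+\tfrac\eta2\|e(y)-\theta\|^2+\big(\|y-x\|-\inner\theta{y-x}\big)\le I(x,y).
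\]
Since $T^\eta$ is bounded, the vectors $e(x)-\theta$, $e(y)-\theta$ and $y-x-\|y-x\|\theta$ are all $O(\sqrt{I(x,y)})$. Let $P$ be the orthogonal projection onto $e(x)^\perp$. Then $P(w-z)=P(y-x)-tPe(y)=O(\sqrt{I(x,y)})$. The transversality condition $|e_i|\ge\delta$ on the section gives $\|P(w-z)\|\ge\delta\|w-z\|$.
\end{proof}

\begin{lemma}\label{lem:expansion}
For almost every $z$ in a section $Z$ there are an isomorphism $L_0:\R^n\to\chi(z)^\perp$ and a symmetric operator $S$ on $\chi(z)^\perp$ with the following property. Put $L_s=(\mathrm{Id}+sS)L_0$, $x_\eps=\Psi(s,z+\sqrt\eps\zeta)$ and $y_\eps=\Psi(t,z+\sqrt\eps\omega)$. Then, locally uniformly on $\{s<t\}$,
\[
\lim_{\eps\to0}\frac{\|y_\eps-x_\eps\|-\inner{\chi(z)}{y_\eps-x_\eps}}\eps=\frac{\|L_t\omega-L_s\zeta\|^2}{2(t-s)} .
\]
\end{lemma}

\begin{proof}
On $H=\R^n$ define
\[
\bar u(z'):=\sup_{z\in Z}\Big\{u(z)+\inner{\chi(z)}{z'-z}-\frac{\|z'-z\|^2}{2\delta}\Big\}.
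\]
This function is semiconvex. By \eqref{eq:lower} it is at most $u$, with equality on $Z$. So the component of $\chi(z)$ parallel to $H$ is a subgradient of $\bar u$ at each $z\in Z$. By Alexandrov's theorem \cite[Theorem 14.25]{Vil}, at almost every point the subdifferential of $\bar u$ has a first-order expansion with a symmetric matrix.

Let $z\in Z$ be such a point which is also a density point of $Z$ and a point of differentiability of $\chi$. Then $\inner{D\chi(z)h}{h'}$ is symmetric in $h,h'\in\R^n$. Since $\|\chi\|=1$ on $Z$, the range of $D\chi(z)$ lies in $\chi(z)^\perp$. Let $P$ be the orthogonal projection onto $\chi(z)^\perp$. By transversality $L_0:=P|_{\R^n}$ is an isomorphism. The operator $S:=D\chi(z)L_0^{-1}$ is symmetric, because $\inner{SL_0h}{L_0h'}=\inner{D\chi(z)h}{h'}$.

Locally uniformly, we have $\inner{\chi(z)}{y_\eps-x_\eps}\to t-s$ and $\eps^{-1/2}P(y_\eps-x_\eps)\to L_t\omega-L_s\zeta$. The claim follows from the identity $\|v\|-\inner{\chi(z)}v=\|Pv\|^2/(\|v\|+\inner{\chi(z)}v)$.
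\end{proof}

\begin{lemma}\label{lem:unique}
Let $\kappa$ and $\kappa'=e^{B(t)-A(s)}\kappa$ be finite measures on $\R^2$ with the same marginals, where $A,B$ are real Borel functions. Then $\kappa=\kappa'$. In particular, two given measures on an interval $J$ have at most one coupling of the form \eqref{eq:form}.
\end{lemma}

\begin{proof}
Equality of the marginals gives $\int(\tanh B(t)-\tanh A(s))(e^{B(t)-A(s)}-1)\dd\kappa=0$. The integrand is positive unless $A(s)=B(t)$.
\end{proof}

\end{document}
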